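\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[english]{babel}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\s}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\g}{\mathfrak g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\SO}[1]{\mathbf{SO}(#1)}
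\newcommand{\SU}[1]{\mathbf{SU}(#1)}
\newcommand{\Sym}[1]{\mathbf{Sp}(#1)}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Biharmonic submanifolds]{Biharmonic submanifolds of spheres\\ with prescribed mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the mean curvature of a closed biharmonic submanifold of a sphere can be an essentially arbitrary function. Let $B$ be any closed connected manifold. For a $C^\infty$-dense set of Riemannian metrics $g$ and positive functions $h$ on $B$, we construct a closed embedded biharmonic submanifold of a unit sphere which fibres over $(B,g)$ by a harmonic Riemannian submersion and whose tension field has length exactly $h$. The same holds in the classical compact simple Lie groups. The embeddings are built from the matrix coefficients of the standard representation of $\SO d$ and the characters of a torus.
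\end{abstract}

\maketitle

\section{Introduction}

The idea behind this paper can already be seen on the unit circle. Consider the vectors $\psi=(\cos t,\sin t,0)$, $\eta=(0,0,\cos t)$, $e=(0,0,1)$ and the symmetric matrix
$$
W=\psi\psi^t+\psi\eta^t+\eta\psi^t+ee^t .
$$
They satisfy
\begin{equation}\label{eq-circle}
\psi''+W\psi=\eta,\qquad \eta''+W\eta=|\eta|^2\,\psi .
\end{equation}
These would be the equations of a biharmonic submanifold of a sphere, with tension field $\eta$, if $W$ were a scalar equal to the dimension. The entries of $W$ are quadratic forms in $\psi$. We shall see that this allows us to produce $W$ from the Laplace-Beltrami operator of a compact Lie group attached to each point of the circle. This gives the following result, proved in Example \ref{ex-eigenfunction}.

\begin{proposition}\label{prop-circle}
There is a compact Lie group $G$ and a biharmonic immersion of $\s^1\times G$ into a unit sphere whose tension field has length $|\cos t|$.
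\end{proposition}

A submanifold is {\it biharmonic} if its inclusion is a critical point of the bienergy, see \cite{Jiang}. Minimal submanifolds have this property, and the basic question is which other mean curvatures can occur. Throughout, {\it mean curvature} means the length of the tension field, i.e. of the trace of the second fundamental form; we do not divide by the dimension.

For Euclidean space, Chen \cite{Chen} conjectured that the mean curvature must vanish. This has recently been proved for hypersurfaces, see \cite{FHY,Wang-1}, and for surfaces \cite{Wang-2}. Spheres do contain non-minimal examples \cite{CMO}, and Balmu\c s, Montaldo and Oniciuc \cite{BMO} conjectured that their mean curvature is always constant. Positive results are known for hypersurfaces of small dimension, see \cite{FHZ}, and for certain surfaces of $\s^4$, see \cite{AMOS}. All the examples that we know from the literature have constant mean curvature.

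Our main result, Theorem \ref{theo-dense}, shows that in high codimension the truth lies at the opposite extreme. Take any closed connected manifold $B$, any metric $g$ on it and any positive function $h$. {\it After an arbitrarily small perturbation of $g$ and $h$, there is a closed embedded biharmonic submanifold of a unit sphere which fibres over $(B,g)$ and has mean curvature $h$.} By Theorem \ref{theo-exact}, no perturbation is needed for algebraic data with rational coefficients. In Theorem \ref{theo-groups} we transfer the result to $\SO l$, $\SU l$ and $\Sym l$.

The biharmonic equation for a submanifold is overdetermined, so one cannot expect to correct an approximate solution with the implicit function theorem. Our construction is therefore exact. Its starting point is the use of matrix coefficients in the work of Gudmundsson, Montaldo and Ratto \cite{GMR} on biharmonic functions, and in \cite{GS} before that. There the metric on the group is biinvariant. We multiply the coefficients of $\SO d$ by characters of a torus $T^r$, and we let the left-invariant metric on $\SO d\times T^r$ vary with the point of $B$. Theorem \ref{theo-lifting} shows that this creates a large class of matrix potentials on $B$, and Proposition \ref{prop-model} shows that the class is large enough.

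Several ingredients are classical. The reduction by a symmetry group goes back to Hsiang and Lawson \cite{HL}, and the treatment of the induced metric as a linear function of a Gram matrix to do Carmo and Wallach \cite{dCW}. Torus orbits over intersections of quadrics were used by Mironov and Panov \cite{MP} to obtain Lagrangian submanifolds. The choice of subspace in the proof of Theorem \ref{theo-lifting} is a form of Naimark's dilation. We also rely on the theorems of Nash \cite{Nash-2} and Powers \cite{Powers}. An appendix adapts Nash's algebraic approximation argument \cite{Nash-1} to our needs.

Our submanifolds have large dimension and codimension, both depending on the data. We prove nothing about hypersurfaces or surfaces in spheres, and we do not settle Chen's conjecture.

\section{Biharmonic submanifolds of spheres}

For functions on a Riemannian manifold we use the Laplace-Beltrami operator and the conformality operator
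$$
\tau(f)=\Div(\nabla f),\qquad \kappa(f_1,f_2)=\ip{\nabla f_1}{\nabla f_2}.
$$
The operator $\tau$ acts on vector-valued functions componentwise. We write $\ip\cdot\cdot$ for the real Euclidean scalar product on $\R^k$ and on $\C^k$, and we put $\ip XY=\trace XY^t$ for real matrices. For a map $v$ into $\R^k$, the symbol $dv^2$ denotes the tensor $\sum_i dv_i^2$.

Let $\phi$ be an isometric immersion of an $m$-dimensional manifold $M$ into the unit sphere of a Euclidean space. Its tension field, as a map into the sphere, is
$$
\cH=\tau(\phi)+m\,\phi .
$$
This field is orthogonal to $\phi$ and to $d\phi$, and the mean curvature is $|\cH|$. By \cite{Jiang}, the immersion is biharmonic exactly when
\begin{equation}\label{eq-bitension}
\trace\nabla^2\cH+\trace R(\cH,d\phi)d\phi=0,
\end{equation}
where $\nabla$ and $R$ are the connection and the curvature of the sphere.

\begin{lemma}\label{lem-criterion}
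The immersion $\phi$ is biharmonic if and only if $\tau(\cH)+m\,\cH$ is everywhere a multiple of $\phi$.
\end{lemma}

\begin{proof}
Since $\cH$ is normal to $M$, the curvature term in \eqref{eq-bitension} equals $m\cH$. For the same reason $\ip{d\cH}{\phi}=0$, so $\nabla\cH=d\cH$. Hence $\trace\nabla^2\cH$ is the part of $\tau(\cH)$ orthogonal to $\phi$.
\end{proof}

\begin{remark}\label{rem-bound}
For a biharmonic $\phi$ we have $\frac12\tau(|\cH|^2)=|d\cH|^2-m|\cH|^2$. Moreover $\ip{d\cH}{d\phi}=-|\cH|^2$, so $|d\cH|^2\ge|\cH|^4/m$. If $M$ is closed, the maximum principle gives the known bound $|\cH|\le m$. The dimension in our theorems must therefore depend on the prescribed function.
\end{remark}

We shall repeatedly use the following consequence of diagonalisation and Lagrange's four-square theorem: {\it a positive definite rational quadratic form in $s$ variables is a sum of $4s$ squares of rational linear forms.}

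\section{The Riemannian Lie group $\SO d\times T^r$}\label{sec-group}

In this section we describe a family of left-invariant metrics on $\SO d\times T^r$, each induced by an immersion into a sphere, and we compute their Laplace-Beltrami operators.

Let $d\ge3$, let $\g=\mathfrak{so}(d)$ and put
$$
N=\dim\g=\frac{d(d-1)}2,\qquad c=\frac Nd=\frac{d-1}2 .
$$
The matrices $Y_{ab}=(E_{ab}-E_{ba})/\sqrt2$ with $a<b$ form an orthonormal basis of $\g$. A sum over $Y$ will always run over this basis. We have $\sum_YY^2=-c\,I$.

Let $\Gamma$ be the finite group of signed permutation matrices of size $d$. We denote by $\E$ the average over $R\in\Gamma$ and write $X^R=RXR^{-1}$.

\begin{lemma}\label{lem-schur}
For $X,X',S,S'\in\g$ and $v\in\C^d$ we have
$$
\E\,X^R=0,\qquad \E\,|XRv|^2=\frac{|X|^2|v|^2}{d},\qquad
\E\,\ip X{S^R}\ip{X'}{S'^R}=\frac{\ip X{X'}\ip S{S'}}N .
$$
\end{lemma}

\begin{proof}
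The diagonal elements of $\Gamma$ act on the lines $\R Y_{ab}$ by distinct non-trivial characters, and $\Gamma$ permutes these lines transitively. So $\g$ is a non-trivial absolutely irreducible representation of $\Gamma$. The same argument applies to $\R^d$. The three identities are now Schur's orthogonality relations.
\end{proof}

Fix a subspace $\cS\subset\g$ which is spanned by rational matrices, and an orthonormal basis $S_1,\dots,S_s$ of $\cS$. For $R\in\Gamma$ we define a linear form on $\g^s$ by
$$
\lambda_R(\theta)=\sum_{j=1}^s\ip{\theta_j}{S_j^R},\qquad \theta=(\theta_1,\dots,\theta_s).
$$
Identify $\theta$ with $\sum_j\theta_j\otimes S_j\in\g\otimes\cS$. Then $\lambda_R(X\otimes S)=\ip X{S^R}$, so these forms are rational. They have no common kernel, because $\E\,\lambda_R(\theta)^2=|\theta|^2/N$. It follows that
$$
\Lambda=\{\theta\in\g^s\ |\ \lambda_R(\theta)\in2\pi\Z\ \text{ for all }R\in\Gamma\}
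$$
is a lattice of full rank. Put $T^r=\g^s/\Lambda$, where $r=Ns$, and $G=\SO d\times T^r$.

To each $v\in\C^d$ we associate the map
$$
\Phi_v:G\to(\C^d)^\Gamma,\qquad
\Phi_v(z,\theta)=|\Gamma|^{-1/2}\big(e^{i\lambda_R(\theta)}\,zRv\big)_{R\in\Gamma}.
$$
It depends linearly on $v$, and $\ip{\Phi_v}{\Phi_w}=\ip vw$ at every point of $G$.

For a unit vector $x=a+ib$ with $a,b\in\R^d$ we put $\mu(x)=ab^t-ba^t\in\g$. Then $\ip{Xx}{ix}=\ip X{\mu(x)}$ for all $X\in\g$, and $|\mu(x)|^2\le\frac12<c$.

\begin{proposition}\label{prop-fibre}
Let $x\in\C^d$ be a unit vector and let $q=\sum_jq_jS_j$ be the orthogonal projection of $\mu(x)$ onto $\cS$.
\begin{enumerate}
\item[(a)] For all $v,w\in\C^d$ we have $\ip{\Phi_v}{d\Phi_w}=0$.
\item[(b)] The map $\Phi_x$ is an immersion. It induces the left-invariant metric $g_x$ whose quadratic form on the Lie algebra $\g\oplus\g^s$ is
$$
(X,\xi)\mapsto\frac1N\Big((c-|q|^2)\,|X|^2+\sum_j|\xi_j+q_jX|^2\Big).
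$$
\item[(c)] For this metric and every $v\in\C^d$ we have $\tau(\Phi_v)=-\Phi_{\cV v}$, where
$$
\cV=Ns+\frac{N}{c-|q|^2}\,\big(c+|q|^2+2iq\big).
$$
\end{enumerate}
\end{proposition}

\begin{proof}
The left-invariant field $(X,\xi)$ acts on the $R$-component of $\Phi_v$ by replacing $Rv$ with $(X+i\lambda_R(\xi))Rv$. Statement (a) follows, since $\E\,R^{-1}XR=0$ and $\E\,\lambda_R=0$.

For (b), Lemma \ref{lem-schur} gives
\begin{align*}
\E\,|(X+i\lambda_R(\xi))Rx|^2
&=\E\,|XRx|^2+\E\,\lambda_R(\xi)^2+2\,\E\,\lambda_R(\xi)\ip X{\mu(x)^R}\\
&=\frac1N\Big(c\,|X|^2+\sum_j|\xi_j|^2+2\sum_jq_j\ip{\xi_j}X\Big),
\end{align*}
and we complete the square.

For (c), let $\partial_{j,Y}$ be the field with $X=0$, $\xi_j=Y$ and all other $\xi_i=0$. By (b), the fields
$$
\sqrt N\,\partial_{j,Y}\qquad\text{and}\qquad
\sqrt{\frac N{c-|q|^2}}\;(Y,-q_1Y,\dots,-q_sY)
$$
form an orthonormal frame. As $G$ is unimodular, $\tau$ is the sum of their squares. On the $R$-component, the first family contributes $-N\sum_{j,Y}\ip Y{S_j^R}^2=-Ns$. The second contributes $N/(c-|q|^2)$ times
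$$
\sum_Y\big(Y-i\ip Y{q^R}\big)^2=-c-|q|^2-2i\,q^R .
$$
Finally, $q^RRv=Rqv$.
\end{proof}

\section{Matrix potentials}

In this section we let the vector $x$ depend on a point of a manifold $B$. A suitable choice of $\cS$ then turns $\cV$ into a prescribed potential on $B$.

\begin{definition}\label{def-admissible}
Let $\psi:(B,g)\to\s^{k-1}$ be an isometric immersion of a manifold of dimension $n\ge1$. Let $\cI(\psi)$ be the set of rational symmetric matrices $P$ with $\ip{P\psi}\psi\equiv0$. A matrix-valued function $W$ on $B$ is {\it admissible} if it is a finite sum
$$
W=n\,\psi\psi^t+\sum_i\ip{F_i\psi}{\psi}\,P_i ,
$$
where the $F_i$ are rational symmetric matrices and $P_i\in\cI(\psi)$.
\end{definition}

\begin{theorem}[Lifting principle]\label{theo-lifting}
Let $W$ be admissible for $\psi$, let $d$ be a sufficiently large odd integer and let $r=d(d-1)k(k+1)/4$. Put $M=B\times\SO d\times T^r$ and $m=\dim M$, and let $\pi:M\to B$ be the projection. Then there is a metric on $M$, and for each smooth $v:B\to\R^k$ a lift $\hat v$ from $M$ to a fixed Euclidean space, with the following properties.
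\begin{enumerate}
\item[(a)] The lifting $v\mapsto\hat v$ is linear over $C^\infty(B)$, and $|\hat v|=|v|\circ\pi$.
\item[(b)] The map $\hat\psi$ is an isometric immersion, and $\pi$ is a Riemannian submersion onto $(B,g)$ with minimal fibres.
\item[(c)] The function $\tau(\hat v)+m\,\hat v$ is the lift of $\tau(v)+Wv$.
\item[(d)] If $\psi$ is injective and one of its components is a non-zero constant, then $\hat\psi$ is injective.
\end{enumerate}
\end{theorem}

\begin{proof}
The space of real symmetric $k\times k$ matrices has dimension $s=k(k+1)/2$. For a positive integer $C$, define a rational self-adjoint operator on it by
$$
\cK A=nA+\sum_i\big(\ip{F_i}AP_i+\ip{P_i}AF_i+C\ip{P_i}AP_i\big).
$$
Then $\cK(\psi\psi^t)=W$. Since $\ip{\cK A}A\ge n|A|^2-C^{-1}\sum_i\ip{F_i}A^2$, we can fix $C$ so that $\cK$ is positive definite.

With $N$ and $c$ as in Section \ref{sec-group}, put
$$
\varepsilon=\frac{c}{N+n/2}\in\Q .
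$$
We have $\varepsilon<1/d$. For large $d$, the rational quadratic form $\ip{(\varepsilon\cK)^{-1}A}A-|A|^2$ is therefore positive definite, and hence a sum of $4s$ squares of rational linear forms. We also assume that $d>2k$ and $\dim\mathfrak{so}(d-2k)\ge4s$. Place these linear forms above the diagonal of a matrix $L(A)\in\mathfrak{so}(d-2k)$, with zeros in the remaining places, and define
$$
\sigma(A)=\begin{bmatrix}0&A&0\\-A&0&0\\0&0&L(A)\end{bmatrix}\in\g .
$$
The map $\sigma$ is rational and linear, and it satisfies
\begin{equation}\label{eq-sigma}
\ip{\sigma(A)}{\sigma(A')}=2\,\ip{(\varepsilon\cK)^{-1}A}{A'}.
\end{equation}
We apply Section \ref{sec-group} to the image $\cS$ of $\sigma$, which has dimension $s$.

Let $\iota:\R^k\to\C^d$ be the real-linear isometry $\iota(v)=(v,iv,0)/\sqrt2$. It satisfies
\begin{equation}\label{eq-iota}
\sigma(A)\,\iota(v)=i\,\iota(Av).
\end{equation}
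We define the lift by $\hat v(p,z,\theta)=\Phi_{\iota(v(p))}(z,\theta)$. Statement (a) is then clear.

Put $x=\iota(\psi)$. By \eqref{eq-iota} and \eqref{eq-sigma}, for every $A$,
$$
\ip{\mu(x)}{\sigma(A)}=\ip{\sigma(A)x}{ix}=\ip{\psi\psi^t}A=\frac\varepsilon2\,\ip{\sigma(W)}{\sigma(A)}.
$$
So the projection of $\mu(x)$ onto $\cS$ satisfies
\begin{equation}\label{eq-q}
q=\frac\varepsilon2\,\sigma(W),\qquad
|q|^2=\frac\varepsilon2\,\ip{W\psi}\psi=\frac{\varepsilon n}2,\qquad
c-|q|^2=N\varepsilon .
\end{equation}

By Proposition \ref{prop-fibre}(a) and (b), the map $\hat\psi$ induces the orthogonal sum $g+g_{x(p)}$, which we take as the metric on $M$. The volume form of $g_x$ depends only on $|q|$, and by \eqref{eq-q} this is constant on $B$. So the fibres of $\pi$ are minimal, which proves (b). For the same reason, the Laplace-Beltrami operator of $M$ is the sum of those of $(B,g)$ and $(G,g_{x(p)})$.

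Equations \eqref{eq-iota} and \eqref{eq-q} give $2iq\,\iota(v)=-\varepsilon\,\iota(Wv)$ and $c+|q|^2=(N+n)\varepsilon$. Thus
$$
\cV\,\iota(v)=(Ns+N+n)\,\iota(v)-\iota(Wv)=\iota(mv-Wv),
$$
and (c) follows from Proposition \ref{prop-fibre}(c).

For (d), we may assume that $\psi_1$ is a non-zero constant. Then so are $x_1$ and $x_{k+1}$. Since $\hat\psi$ is equivariant under $G$, it is enough to show that
\begin{equation}\label{eq-injective}
e^{i\lambda_R(\theta)}\,zRx(p)=Rx(p')\quad\text{for all }R\in\Gamma
\end{equation}
forces $z=I$, $\theta\in\Lambda$ and $p=p'$.

Let $J$ be a set of $2k$ indices and let $a\in J$. Choose $R$ mapping the first $2k$ coordinate axes to those indexed by $J$, with $Re_1=e_a$. Let $R'$ differ from $R$ only in that $R'e_1=-e_a$. By \eqref{eq-injective}, both $zRx(p)$ and $zR'x(p)$ lie in $\C^J$, and hence so does their difference $2x_1\,ze_a$. Letting $J$ vary, we see that $z$ is diagonal.

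Now let $R$ be arbitrary, with $Re_1=\pm e_a$ and $Re_{k+1}=\pm e_b$. The components $a$ and $b$ of \eqref{eq-injective} read $e^{i\lambda_R(\theta)}z_{aa}=1=e^{i\lambda_R(\theta)}z_{bb}$. Thus $z=\pm I$, and $z=I$ because $d$ is odd. It follows that $\theta\in\Lambda$ and $x(p)=x(p')$, so $p=p'$.
\end{proof}

\begin{corollary}\label{cor-biharmonic}
Let $W$ be admissible for $\psi$, and suppose that $\eta:B\to\R^k$ satisfies
\begin{equation}\label{eq-system}
\tau(\psi)+W\psi=\eta,\qquad \tau(\eta)+W\eta=|\eta|^2\,\psi .
\end{equation}
Then $\hat\psi$ is a biharmonic immersion into a unit sphere, with mean curvature $|\eta|\circ\pi$.
\end{corollary}

\begin{proof}
By Theorem \ref{theo-lifting}, $\cH=\hat\eta$ and $\tau(\cH)+m\cH=|\cH|^2\hat\psi$. Now apply Lemma \ref{lem-criterion}.
\end{proof}

\begin{example}\label{ex-eigenfunction}
Let $\psi$ be a minimal isometric immersion of $B$ into a unit sphere, so that $\tau(\psi)=-n\psi$. Let $h$ be a rational linear combination of its components. Add one coordinate to the target space, with unit vector $e$, and put
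$$
\eta=h\,e,\qquad W=n\,\psi\psi^t+h\,(e\psi^t+\psi e^t)+n\,ee^t .
$$
The matrices $ee_a^t+e_ae^t$ and $ee^t$ belong to $\cI(\psi)$. Their coefficients $h\psi_a$ and $n=n|\psi|^2$ are rational quadratic forms in $\psi$. So $W$ is admissible, and \eqref{eq-system} holds by inspection. We obtain a biharmonic immersion with mean curvature $|h|\circ\pi$.

For the circle this is \eqref{eq-circle}, and Proposition \ref{prop-circle} follows. We may also take $B=\SO l$ and $\psi(y)=y/\sqrt l$. This immersion is minimal because the matrix coefficients are eigenfunctions with a common eigenvalue, see \cite{GS,GMR}. The mean curvature is then, for example, $|y_{11}|/\sqrt l$.
\end{example}

\section{Algebraic manifolds}\label{sec-algebraic}

A general embedding $\psi$ is not minimal, so the potential must also cancel its tension field. In this section we construct embeddings of algebraic manifolds for which this is possible.

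\begin{definition}\label{def-algebraic}
A closed connected submanifold $B\subset\R^l$ of dimension $n\ge1$ is {\it $\Q$-algebraic} if there are polynomials $f_1,\dots,f_t\in\Q[y_1,\dots,y_l]$ such that
\begin{enumerate}
\item[(a)] $f_1=|y|^2-\rho$ for some rational $\rho>0$,
\item[(b)] $B$ is a connected component of their common zero set $Z\subset\R^l$,
\item[(c)] their Jacobian matrix has rank $l-n$ at every point of $Z$.
\end{enumerate}
An {\it algebraic pair} $(g,h)$ on $B$ consists of a positive rational multiple $g$ of the induced metric and a polynomial $h\in\Q[y]$ which is positive on $Z$.
\end{definition}

For the rest of this section we fix such $B$, $g$ and $h$. The operators $\tau$ and $\kappa$ are those of $g$, and $\Sigma$ denotes the sphere $\{|y|^2=\rho\}$. A {\it relation} among functions $u_1,\dots,u_k$ on $B$ is a polynomial $f\in\Q[U_1,\dots,U_k]$ with $f(u)\equiv0$.

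\begin{lemma}\label{lem-ring}
There is a polynomial $D\in\Q[y]$, positive on $\Sigma$, such that the algebra $\cA=\Q[y,1/D]$ of functions on $B$ has the following properties.
\begin{enumerate}
\item[(a)] $\cA$ contains $1/h$ and is closed under $\tau$ and $\kappa$.
\item[(b)] Let $u_1,\dots,u_k$ generate $\cA$ and let $\xi\in\cA^k$ satisfy $\sum_i\xi_i\,du_i=0$. Then $\xi$ is an $\cA$-linear combination of gradients $(\nabla f)(u)$ of relations $f$ among the $u_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J$ be the Jacobian matrix of $f_1,\dots,f_t$. Let $\delta\in\Q[y]$ be the elementary symmetric function of degree $l-n$ in the eigenvalues of $J^tJ$. It is positive on $Z$. So $D=\delta h+C\sum_jf_j^2$ is positive on $\Sigma$ for a large integer $C$. On $B$ we have $D=\delta h$, so $\cA$ contains $1/\delta$ and $1/h$.

On $B$, the characteristic polynomial of $J^tJ$ has the form $\lambda^n\chi(\lambda)$ with $\chi(0)=\pm\delta$. The orthogonal projection onto $TB=\ker J$ is $\Pi=\chi(J^tJ)/\chi(0)$. It has entries in $\cA$, and $I-\Pi=J^tJ'$ for a matrix $J'$ over $\cA$. The matrix $(\kappa(y_i,y_j))$ is a rational multiple of $\Pi$, so $\cA$ is closed under $\kappa$. The function $\tau(f)$ is a fixed rational multiple of $\sum_i\kappa(\kappa(f,y_i),y_i)$. This proves (a).

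The module $\Omega$ of K\"ahler differentials of $\cA$ over $\Q$ is generated by the $dy_i$. Suppose that $\sum_i\zeta_i\,dy_i$, with $\zeta\in\cA^l$, vanishes as a $1$-form on $B$. Then $\Pi\zeta=0$, so $\zeta=J^tJ'\zeta$. Thus $\sum_i\zeta_i\,dy_i$ is an $\cA$-linear combination of the $df_j$, and it vanishes in $\Omega$. This shows that $\Omega$ injects into the $1$-forms on $B$. For any generators $u_1,\dots,u_k$, the module $\Omega$ is the quotient of $\bigoplus_i\cA\,du_i$ by the differentials of the relations. Statement (b) follows.
\end{proof}

The next step is to make $1/D$ a coordinate without changing the metric, except by a constant factor. We need the rational version of Schm\"udgen's theorem \cite{Schmudgen}, due to Powers \cite{Powers}. In the case of a sphere it states that {\it a polynomial in $\Q[y]$ which is positive on $\Sigma$ agrees on $\Sigma$ with a sum of squares of elements of $\Q[y]$.}

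\begin{lemma}\label{lem-generators}
The algebra $\cA$ has generators $u=(u_1,\dots,u_k)$ such that
\begin{enumerate}
\item[(a)] $|u|=1$ and $du^2=\gamma g$ for some rational $\gamma>0$,
\item[(b)] $u_1$ is a non-zero rational constant,
\item[(c)] the ideal of relations among the $u_i$ is generated by $U_1-u_1$ and quadratic forms.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a finite tuple $v$ of elements of $\cA$ {\it balanced} if $|v|^2$ is a rational constant and $dv^2$ is a rational multiple of $g$. The tuples $(1)$ and $y$ are balanced. If $|v|$ and $|w|$ are constant, then
\begin{equation}\label{eq-tensor}
d(v\otimes w)^2=|w|^2\,dv^2+|v|^2\,dw^2 .
\end{equation}
So tensor products of balanced tuples are balanced, and so are concatenations. The rational linear combinations of components of balanced tuples therefore form a subalgebra $\cB\subset\cA$ which contains $\Q[y]$.

Every tuple in $\cB$ can be extended to a balanced one. Indeed, write it as $Tv$ with $v$ balanced and $T$ a rational matrix. For a large integer $C$ there is a rational matrix $T'$ with $T^tT+T'^tT'=C\,I$. Then $(Tv,T'v)$ is balanced.

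We claim that $1/D\in\cB$. By the theorem of Powers, for a large integer $C$ there is a tuple $b$ in $\Q[y]$ with $CD=1+|b|^2$ on $\Sigma$. The tuple
$$
w=\frac{(1-|b|^2,\ 2b)}{CD}
$$
has $|w|=1$ and $1+w_1=2/(CD)$. Choose $E\in\Q[y]$ so that $a=1-ED$ satisfies $|a|<\frac12$ on $\Sigma$. By the same theorem, there is a tuple $a'$ in $\Q[y]$ such that $v=(a,a')$ has $|v|^2=\frac14$ on $\Sigma$. The tuple $p=(1-a)w=EDw$ is polynomial, so $(p,v)$ extends to a balanced tuple $(p,v,p')$. Consider
$$
V=(w,\ p-aw,\ p-aw,\ 2a'\otimes w,\ 2p').
$$
Since $w=p+aw$, the parallelogram law and \eqref{eq-tensor} give
\begin{gather*}
2\,dw^2+2\,d(p-aw)^2=4\,dp^2+4\,d(aw)^2,\\
4\,d(aw)^2+4\,d(a'\otimes w)^2=dw^2+4\,dv^2 .
\end{gather*}
Adding these, we obtain $dV^2=4\,(dp^2+dv^2+dp'^2)$. The same computation for the norms gives $|V|^2=4\,(|p|^2+|p'|^2)$, which is a rational constant because $|v|^2=\frac14$. So $V$ is balanced and $w_1\in\cB$. This proves the claim, and hence $\cB=\cA$.

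Now take a balanced tuple $V'$ whose components generate $\cA$. For a small rational $\beta\neq0$, the tuple $(\beta,\beta V')$ can be completed by four rational constants to a tuple $u$ of norm one. It satisfies (a) and (b).

To achieve (c), choose $j\ge1$ so that the relations among $u_2,\dots,u_k$ are generated in degree at most $j$, and replace $u$ by $u^{\otimes j}$. This preserves (a) and (b). Up to repetitions and non-zero rational factors, the new components are the monomials of degree at most $j$ in $u_2,\dots,u_k$. Consider the relation fixing the first component, the linear relations identifying repeated components, and the quadratic relations writing each monomial of degree at least two as a product of two of lower degree. Modulo these, the polynomial ring in the new variables is $\Q[U_2,\dots,U_k]$. The old generating relations have degree at most one in the new variables. So the new ideal is generated in degree at most two. Modulo the relation fixing the first component, every polynomial of degree at most two is a quadratic form.
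\end{proof}

\begin{proposition}\label{prop-model}
Let $\cF\subset\cA$ be finite. There is an isometric embedding $\psi$ of $(B,g)$ into a unit sphere, one of whose components is a non-zero rational constant, such that
\begin{equation}\label{eq-model}
\tau(\psi)+n\psi=A\psi,\qquad A=\sum_ia_iP_i,\qquad P_i\in\cI(\psi).
\end{equation}
Moreover, the functions $a_i$ and the elements of $\cF$ are rational linear combinations of the components of $\psi$.
\end{proposition}

\begin{proof}
Take $u$ from Lemma \ref{lem-generators}. It is an embedding, because the $y_i$ are polynomials in $u$. The vector $\nu=\tau(u)+n\gamma u\in\cA^k$ is orthogonal to $u$ and to $du$. By Lemmas \ref{lem-ring}(b) and \ref{lem-generators}(c), we can write $\nu=A_1u+a\,e_1$. Here $a\in\cA$, and $A_1$ is an $\cA$-linear combination of matrices in $\cI(u)$. Taking the scalar product with $u$ gives $a\,u_1=0$. Thus
\begin{equation}\label{eq-A1}
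\tau(u)+n\gamma u=A_1u .
\end{equation}

Next, identify $\R^k\otimes\R^k$ with the $k\times k$ matrices. The matrix $\Theta=(\kappa(u_a,u_b))$ is symmetric, has entries in $\cA$ and satisfies $\Theta u=0$. Let $A_2$ be the symmetric operator on $\R^k\otimes\R^k$ with quadratic form
\begin{align*}
\ip{A_2X}X&=2\sum_{a,b,a',b'}\Theta_{ab}\,u_{a'}u_{b'}\,(X_{ab}X_{a'b'}-X_{aa'}X_{bb'})\\
&=2\ip\Theta X\ip{Xu}u-2\ip{\Theta Xu}{Xu}.
\end{align*}
The first expression shows that $A_2$ is an $\cA$-linear combination of matrices in $\cI(u\otimes u)$. Polarising the second and using $\Theta u=0$, we find
\begin{equation}\label{eq-A2}
A_2(u\otimes u)=\Theta .
\end{equation}

Now let $v=u^{\otimes K}$, so that $dv^2=K\gamma g$. Let $A_1^{(i)}$ denote $A_1$ acting on the factor $i$, and let $A_2^{(ij)}$ denote $A_2$ acting on the factors $i$ and $j$. The product rule for $\tau$, together with \eqref{eq-A1} and \eqref{eq-A2}, yields
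$$
\tau(v)+nK\gamma\,v=A'v,\qquad A'=\sum_iA_1^{(i)}+\sum_{i\ne j}A_2^{(ij)} .
$$
The operator $A'$ is a combination of matrices in $\cI(v)$. Its coefficients belong to a finite subset of $\cA$ which does not depend on $K$. Choose $K\ge1/\gamma$ so large that these coefficients and the elements of $\cF$ are rational polynomials of degree at most $K$ in $u$. Since $u_1$ is a non-zero rational constant, they are then rational linear combinations of the components of $v$.

It remains to correct the scale. Choose $\alpha,\beta\in\Q^4$ with $|\alpha|^2=1/(K\gamma)$ and $|\beta|^2=1-|\alpha|^2$. Then $\psi=(\alpha\otimes v,\beta)$ is an isometric embedding of $(B,g)$ into a unit sphere, and it has a non-zero rational constant among its components. Equation \eqref{eq-model} holds with
$$
A=\big((I\otimes A')\oplus0\big)+P_0,\qquad P_0=n(1-K\gamma)I\oplus nI .
$$
Finally $\ip{P_0\psi}\psi=n(|\alpha|^2-1+|\beta|^2)=0$, so $P_0\in\cI(\psi)$.
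\end{proof}

\section{Prescribed mean curvature}

We can now prove our main results, starting with the algebraic case.

\begin{theorem}\label{theo-exact}
Let $(g,h)$ be an algebraic pair on a $\Q$-algebraic manifold $B$. Then there are integers $d,r$ and an embedding of $M=B\times\SO d\times T^r$ into a unit sphere such that, for the induced metric,
\begin{enumerate}
\item[(a)] the embedding is biharmonic,
\item[(b)] the projection $\pi:M\to(B,g)$ is a Riemannian submersion with minimal fibres,
\item[(c)] the mean curvature of $M$ is $h\circ\pi$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{lem-ring}(a), the set $\cF=\{h,\tau(h)/h\}$ is contained in $\cA$. Take $\psi$ and $A$ from Proposition \ref{prop-model}. Add one coordinate to the target space, with unit vector $e$, and extend $A$ by $Ae=0$. Put
$$
\eta=h\,e,\qquad
W=n\,\psi\psi^t-A+h\,(e\psi^t+\psi e^t)-\frac{\tau(h)}h\,ee^t .
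$$
The matrices $P_i$, $ee_a^t+e_ae^t$ and $ee^t$ belong to $\cI(\psi)$. The functions $1$, $a_i$, $h$ and $\tau(h)/h$ are rational linear forms in $\psi$. Hence the coefficients $a_i$, $h\psi_a$ and $\tau(h)/h$ are rational quadratic forms in $\psi$, and $W$ is admissible. By \eqref{eq-model},
\begin{align*}
\tau(\psi)+W\psi&=\tau(\psi)+n\psi-A\psi+h\,e=\eta,\\
\tau(\eta)+W\eta&=\tau(h)\,e+h^2\psi-\tau(h)\,e=|\eta|^2\psi .
\end{align*}
Corollary \ref{cor-biharmonic} gives (a) and (c), and Theorem \ref{theo-lifting}(b) gives (b). By Theorem \ref{theo-lifting}(d), $\hat\psi$ is an injective immersion of a closed manifold, and so an embedding.
\end{proof}

\begin{example}
Let $B$ be a round sphere $\s^n$, or the group $\SO l$ with $l\ge2$ and its standard biinvariant metric. Then every positive polynomial with rational coefficients on $B$ is the mean curvature of a closed embedded biharmonic submanifold fibred over $B$.
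\end{example}

\begin{theorem}\label{theo-dense}
Let $B$ be a closed connected manifold of positive dimension, $g_0$ a Riemannian metric on $B$ and $h_0$ a smooth positive function. Then every $C^\infty$-neighbourhood of $(g_0,h_0)$ contains a pair $(g,h)$ for which the conclusions of Theorem \ref{theo-exact} hold.
\end{theorem}

\begin{proof}
By Lemma \ref{lem-approximation}, we can identify $B$ with a $\Q$-algebraic manifold in some $\R^l$, so that a rational multiple $g$ of the induced metric is as close to $g_0$ as we wish. Extend $h_0$ to a smooth positive function on $\R^l$. On a closed ball containing $Z$, approximate it in the $C^\infty$-topology by a polynomial $h$ with rational coefficients. Then $(g,h)$ is an algebraic pair, and Theorem \ref{theo-exact} applies.
\end{proof}

\begin{remark}
By (b), the projection $\pi$ is a harmonic morphism of dilation one, see \cite{BW}. As shown in Section 2 of \cite{GMR}, it therefore lifts proper polyharmonic functions on open subsets of $(B,g)$ to proper polyharmonic functions of the same order on $M$.
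\end{remark}

\section{The classical compact simple Lie groups}

In this section we move our submanifolds from spheres to the classical groups.

\begin{theorem}\label{theo-groups}
In Theorems \ref{theo-exact} and \ref{theo-dense}, the unit sphere may be replaced by any of the groups $\SO l$, $\SU l$ and $\Sym l$, for all sufficiently large $l$ and a suitable normalisation of the biinvariant metric.
\end{theorem}

\begin{proof}
A totally geodesic isometric embedding preserves the connection and the curvature tensor. Composition with it therefore preserves both the mean curvature and equation \eqref{eq-bitension}. The standard inclusions $\SO l\subset\SO{l+1}$ and $\SO l\subset\SU l\subset\Sym l$ are totally geodesic. So it is enough to embed the unit sphere of $\R^L$ totally geodesically and homothetically in one group $\SO l$.

We use the classical Clifford spheres. Choose a linear map $\gamma$ from $\R^L$ to the real symmetric $l\times l$ matrices with $\gamma(v)^2=|v|^2I$, and fix a unit vector $v_0$. The linear map $v\mapsto\gamma(v_0)\gamma(v)$ is a homothety which sends the unit sphere into $\SO l$. For orthonormal vectors $a,b$, it sends the great circle $a\cos t+b\sin t$ to the geodesic $\gamma(v_0)\gamma(a)\exp(t\,\gamma(a)\gamma(b))$.
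\end{proof}

\appendix

\section{}

The following lemma is a variant of Nash's theorem \cite{Nash-1}, and the first part of the proof follows his idea. Stronger approximation results over $\Q$ have been obtained by Ghiloni and Savi \cite{GhS}.

\begin{lemma}\label{lem-approximation}
Let $(B,g_0)$ be a closed connected Riemannian manifold of dimension $n\ge1$. Then there are diffeomorphisms from $B$ onto $\Q$-algebraic manifolds which pull back a rational multiple of the induced metric to metrics arbitrarily $C^\infty$-close to $g_0$.
\end{lemma}

\begin{proof}
By \cite{Nash-2}, $(B,g_0)$ has a smooth isometric embedding into some $\R^k$. Compose it with $x\mapsto k^{-1/2}(e^{i\sqrt k\,\beta x_1},\dots,e^{i\sqrt k\,\beta x_k})$, where $\beta>0$ is small and rational. This makes $B$ a submanifold of a unit sphere $\s^{l-1}$, with induced metric $\beta^2g_0$.

Let $U$ be a thin closed tubular neighbourhood of $B$ in $\s^{l-1}$. For $y\in U$, let $P(y)$ be the orthogonal projection of $\R^l$ onto the normal space of $B$ in $\s^{l-1}$ at the point nearest to $y$. Its rank is $j=l-1-n$. The section $P(y)y$ of the image bundle of $P$ vanishes exactly on $B$, and does so transversally.

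Approximate $P$ on $U$, in the $C^\infty$-topology, by a symmetric matrix $\tilde P$ with entries in $\Q[y]$. Let $P'(y)$ be the spectral projection of $\tilde P(y)$ for the eigenvalues near $1$. By transversality, the zero set $B'$ of the section $P'(y)y$ in $U$ is a submanifold which is $C^\infty$-close to $B$.

Consider the following rational equations for a vector $y$ and an $l\times l$ matrix $E$:
$$
|y|^2=1,\quad E=E^t=E^2,\quad \trace E=j,\quad E\tilde P(y)=\tilde P(y)E,\quad Ey=0 .
$$
Their real zero set $Z_0$ is compact and contains the graph $B''$ of $P'$ over $B'$. Let $(\dot y,\dot E)$ solve the linearised equations at a point of $B''$. Then $\dot E$ maps the image of $E$ to its kernel and conversely. The spectra of $\tilde P(y)$ on these two spaces are disjoint, so the linearised commutator equation determines $\dot E$ from $\dot y$. Hence $\dot E=dP'(\dot y)$, and the last equation says that $\dot y$ is tangent to $B'$. The Jacobian thus has an $n$-dimensional kernel along $B''$. In particular, $B''$ is open and closed in $Z_0$.

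Choose a rational polynomial $\chi(y,E)$ with $0<\chi<1$ on $B''$ and $\chi<0$ on $Z_0\setminus B''$. Add two variables and the equations $s_1^2=\chi$ and $s_2^2=1-\chi$. The new real zero set $Z$ consists of four disjoint copies of $B''$, and the Jacobian has an $n$-dimensional kernel at each of its points.

Finally, use the coordinates $(y,\epsilon E,\epsilon s_1,\epsilon s_2)$ with $\epsilon>0$ rational. Then $Z$ lies on the sphere of squared radius $1+\epsilon^2(j+1)$, and we add the equation of this sphere to our list. Each component of $Z$ is now $\Q$-algebraic. As $\epsilon\to0$, its induced metric converges smoothly to that of $B'$, which is close to $\beta^2g_0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMOS}
\c S. Andronic, S. Montaldo, C. Oniciuc, A. Sanna, {\it Biharmonic surfaces with flat normal bundle in the four-dimensional sphere}, arXiv:2611.08066.

\bibitem{BW}
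P. Baird, J. C. Wood, {\it Harmonic morphisms between Riemannian manifolds}, Oxford University Press (2003).

\bibitem{BMO}
A. Balmu\c s, S. Montaldo, C. Oniciuc, {\it Classification results for biharmonic submanifolds in spheres}, Israel J. Math. {\bf 168} (2008), 201--220.

\bibitem{CMO}
R. Caddeo, S. Montaldo, C. Oniciuc, {\it Biharmonic submanifolds in spheres}, Israel J. Math. {\bf 130} (2002), 109--123.

\bibitem{dCW}
M. P. do Carmo, N. R. Wallach, {\it Minimal immersions of spheres into spheres}, Ann. of Math. {\bf 93} (1971), 43--62.

\bibitem{Chen}
B.-Y. Chen, {\it Some open problems and conjectures on submanifolds of finite type}, Soochow J. Math. {\bf 17} (1991), 169--188.

\bibitem{FHY}
Y. Fu, M.-C. Hong, D. Yang, {\it Biharmonic hypersurfaces in space forms}, arXiv:2610.04165.

\bibitem{FHZ}
Y. Fu, M.-C. Hong, X. Zhan, {\it Biharmonic conjectures on hypersurfaces in a space form}, Trans. Amer. Math. Soc. {\bf 376} (2023), 8411--8445.

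\bibitem{GhS}
R. Ghiloni, E. Savi, {\it The Nash--Tognoli theorem over the rationals and its version for isolated singularities}, arXiv:2302.04142.

\bibitem{GMR}
S. Gudmundsson, S. Montaldo, A. Ratto, {\it Biharmonic functions on the classical compact simple Lie groups}, J. Geom. Anal. {\bf 28} (2018), 1525--1547.

\bibitem{GS}
S. Gudmundsson, A. Sakovich, {\it Harmonic morphisms from the classical compact semisimple Lie groups}, Ann. Global Anal. Geom. {\bf 33} (2008), 343--356.

\bibitem{HL}
W.-Y. Hsiang, H. B. Lawson, {\it Minimal submanifolds of low cohomogeneity}, J. Differential Geom. {\bf 5} (1971), 1--38.

\bibitem{Jiang}
G. Y. Jiang, {\it 2-harmonic maps and their first and second variational formulas}, Chinese Ann. Math. Ser. A {\bf 7} (1986), 389--402.

\bibitem{MP}
A. E. Mironov, T. E. Panov, {\it Intersections of quadrics, moment-angle manifolds, and Hamiltonian-minimal Lagrangian embeddings}, Funct. Anal. Appl. {\bf 47} (2013), 38--49.

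\bibitem{Nash-1}
J. Nash, {\it Real algebraic manifolds}, Ann. of Math. {\bf 56} (1952), 405--421.

\bibitem{Nash-2}
J. Nash, {\it The imbedding problem for Riemannian manifolds}, Ann. of Math. {\bf 63} (1956), 20--63.

\bibitem{Powers}
V. Powers, {\it Rational certificates of positivity on compact semialgebraic sets}, Pacific J. Math. {\bf 251} (2011), 385--391.

\bibitem{Schmudgen}
K. Schm\"udgen, {\it The $K$-moment problem for compact semi-algebraic sets}, Math. Ann. {\bf 289} (1991), 203--206.

\bibitem{Wang-1}
Z. Wang, {\it Minimality and nonlinear spectral rigidity of hypersurfaces in real space forms}, arXiv:2610.00214.

\bibitem{Wang-2}
Z. Wang, {\it Chen's conjecture for surfaces in Euclidean space}, arXiv:2612.43909.

\end{thebibliography}

\end{document}
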